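\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\hd}[1]{\par\smallskip\noindent\textbf{#1}}
\begin{document}

\title[Homogenization of convex gradient fields]{Homogenization of gradient fields
with an arbitrary even convex potential in a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

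\keywords{Gradient fields, random Lipschitz functions, Gaussian free field,
homogenization, Steklov smoothing}

\subjclass[2020]{Primary 60K35; Secondary 35B27, 82B41}


\begin{abstract}
Let $\cO\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain with connected exterior.
On a lattice approximation of $\cO$ of mesh $\eps$, we consider the real-valued gradient
field with potential $V$ and zero boundary condition. We assume only that $V$ is even and
convex and that $0<\int e^{-V}<\infty$. Thus $V$ may be flat on intervals, have corners,
and take the value $+\infty$. We prove that the rescaled field converges to the Gaussian
free field as $\eps\to0$. We also bound its covariance operator by a constant multiple of
the lattice Green operator. In particular, a uniformly distributed real Lipschitz function
on the lattice has bounded variance if $d\ge3$, and at most logarithmic variance if $d=2$.
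\end{abstract}

\maketitle

\section*{Introduction}

Our subject is the large-scale behavior of random surfaces of gradient type. General
accounts of this field are given in [Fu], [Sh], [Ve]. For a finite set $\Lambda\subset\Z^d$
and a potential $V$, the surface is the random function $\phi:\Z^d\to\R$ which vanishes
outside $\Lambda$ and has the law
$$
Z_\Lambda^{-1}e^{-H(\phi)}\prod_{x\in\Lambda}d\phi(x),\qquad H(\phi)=\sum_e V(\nabla_e\phi).
\eqno(0.1)
$$
The sum is over the nearest-neighbor edges. A basic conjecture states that, for a wide
class of potentials, $\phi$ looks at large scales like the Gaussian free field.

\hd{0.1. The homogenization approach to gradient fields.}
If $V''\ge c>0$, the Brascamp--Lieb inequality [BL] bounds the covariance operator of $\phi$
by a multiple of the Green operator $G_\Lambda$ of the lattice Dirichlet Laplacian.
Helffer and Sj\"ostrand [HS] expressed the covariance through the inverse of an elliptic
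operator with the random coefficients $V''(\nabla_e\phi)$. By homogenizing this operator,
Naddaf and Spencer [NS] and Giacomin, Olla and Spohn [GOS] proved the conjecture for
$0<c\le V''\le C$. Bounded planar domains were treated in [Mi], and a quantitative theory
was developed in [AW]. In [AT], the upper bound on $V''$ was relaxed with the help of
results on degenerate random conductances (see the survey [An]). Certain nonconvex
potentials were reduced to uniformly elliptic problems in [BiSp], [CD].

\hd{0.2. Degenerate potentials} are much less understood. In 1975, Brascamp, Lieb and
Lebowitz [BLL] raised the question of the size of fluctuations for potentials such as $s^4$
and the \textit{hammock potential}
$$
V(s)=0\ \ \text{for}\ |s|\le1,\qquad V(s)=+\infty\ \ \text{for}\ |s|>1.
\eqno(0.2)
$$
In the case (0.2), $\phi$ is a uniformly distributed Lipschitz function. The scaling limit
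for general convex potentials is among the open problems discussed in [Sh].

Mi{\l}o\'s and Peled [MiP] proved a logarithmic lower bound for the variance on the
two-dimensional torus, allowing (0.2). Peled [Pe] proved localization of Lipschitz
functions in sufficiently high dimensions. Upper bounds of the Gaussian order on the torus
were obtained by Magazinov and Peled [MaP] when $V''>0$ almost everywhere, and by Dario [Da]
when $V\in C^2$ and $V''$ grows like a power. Sellke [Se] proved localization for potentials
which increase at least quadratically near the origin. We know of no earlier proof of
localization for (0.2) on $\Z^3$, nor of the scaling limit under convexity and evenness alone.

\hd{0.3. Main results.}
Let $d\ge2$, and let $V:\R\to(-\infty,\infty]$ be \textit{any} even convex function with
$0<\int e^{-V}<\infty$. Our main results are Theorems 3.5 and 6.1. The first gives
$$
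\Var\sum_x h(x)\phi(x)\le C\,\langle h,G_\Lambda h\rangle
\eqno(0.3)
$$
for every finite $\Lambda$ with connected complement. After a normalization of $V$, the
constant depends only on $d$. The second concerns sets $\Lambda_\eps$ approximating
$\eps^{-1}\cO$. It states that, in distribution,
$$
\eps^{d/2+1}\sum_x h(\eps x)\phi(x)\ \longrightarrow\
\mathcal{N}\Bigl(0,\ \frac1{g^0}\int_\cO h\,(-\Delta_\cO)^{-1}h\Bigr).
\eqno(0.4)
$$
Here $\Delta_\cO$ is the Dirichlet Laplacian, and the \textit{effective coefficient}
$g^0\in(0,\infty)$ depends only on $V$ and $d$.

\hd{0.4. The method} shares two devices with the paper [PSu] by Pakhnin and Suslina on the
periodic Dirichlet problem, which in turn builds on [ZhPas]. There, smoothing in Steklov's
sense makes pointwise bounds on the corrector unnecessary. The discrepancy on the boundary
is then removed by a cut-off in a thin layer, at a cost equal to the square root of the width
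of the layer. In our problem, neither the coefficients nor the solution admit
pointwise bounds. We read off the local slope of the Helffer--Sj\"ostrand solution from its
Steklov averages, form a first order approximation with this slope, and cut off the
discrepancy near the boundary of a cube. This gives the sharp upper bound for the variance
(Lemma 6.4). The matching lower bound shows that the Cram\'er--Rao inequality is
asymptotically an equality, and normality follows by Stein's characterization.

To carry this out we need an energy inequality for an operator whose coefficients may vanish
or be infinite. It is derived from a bound for the joint density of gradients (Lemma 2.1)
and an approximate maximum principle (Lemma 3.3).

Several other ideas are borrowed. Using the motion of the environment to compensate for
vanishing coefficients goes back to [MO], [BiR], [Da]. Percolation of good edges was used
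for variance bounds in [MaP]. Moving nearly saturated clusters rigidly is the idea of [Ri],
[MiP]. Subtracting conditional expectations in blocks is standard in the theory of
equilibrium fluctuations [KL]. The cut-off is used to compare energies, as in De Giorgi's
variational method.

\hd{0.5. Limitations.} Evenness of $V$ and the zero boundary condition are used in
Lemma 2.1. Tilted boundary conditions and integer heights are not covered, and no rate of
convergence is obtained in (0.4).

\hd{0.6. The plan of the paper.} There are six sections. Section 1 describes the potentials
and states the known results that we use. The gradients of the field are studied in
Section 2. Section 3 contains the energy inequality and the proof of (0.3). In Section 4 we
introduce smoothing over clusters. Section 5 deals with Steklov smoothing and defines $g^0$.
The limit (0.4) is proved in Section 6.

\hd{0.7. Notation.} On $\Z^d$, $\dist$ is the graph distance, and balls refer to it.
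The set $\partial D$ consists of the sites outside $D$ adjacent to $D$. For an oriented edge
$e$, $\nabla_ef$ is the increment of $f$ along $e$; $\nabla f(x)\in\R^d$ is the vector of
forward increments. Sites of $\Lambda$ are called \textit{free}, and the others
\textit{pinned}. The symbols $\PP$, $\E$, $\|\cdot\|_p$ refer to the measure (0.1), and
$\tau_x$ denotes the lattice shift. In \S\S1--4, the constants $C,c>0$ depend only on $d$
and on the parameters shown as subscripts. In \S\S5--6 they may also depend on $\cO$ and $h$.

\section*{\S 1. The class of potentials. Known results}

\hd{1.1. Potentials.} We call $V:\R\to[0,\infty]$ \textit{admissible} if it is even and
convex, $V(0)=0$, and $\int e^{-V}=1$. The general case of Subsection 0.3 reduces to this one
by adding a constant and rescaling the heights. An admissible $V$ is \textit{regular} if it is
smooth and $V''$ lies between two positive constants. These two constants will never enter
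the estimates. For $0<\delta<1$, define $t(\delta)$ by $\int_{|s|>t(\delta)}e^{-V}=\delta$.

\hd{Lemma 1.1.} {\it Let $V$ be regular, and let $V(a)=1$, $a>0$. Then $1/3\le a\le1$,
$V'(a)\ge1$, $V(s)\ge|s|-1$, and}
$$
V(t(\delta))\le\log(1/\delta),\quad V'(t(\delta))\le2/\delta,\quad
t(\delta/2)-t(\delta)\ge\delta/4.
\eqno(1.1)
$$

\hd{Proof.} We have $V(s)\le s/a$ on $[0,a]$ and $V(s)\ge s/a$ for $s\ge a$. Hence
$a(1-e^{-1})\le1/2\le a(1+e^{-1})$, and the first assertions follow. The three inequalities
(1.1) follow from $V(t+s)\ge V(t)+V(s)$, from $V(t+s)\ge sV'(t)$ (for $s,t\ge0$), and from
$e^{-V}\le1$, respectively. $\bullet$

\smallskip
Every admissible $V$ is the pointwise limit of regular potentials $V_n$, except possibly at
the endpoints of the interval $\{V<\infty\}$. To get $V_n$, mollify the Moreau--Yosida
regularization, add $s^2/n$, and normalize. Then $V_n'\to V'$ almost everywhere on this
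interval, and the numbers $t(\delta)$ converge. For fixed $\Lambda$, by dominated convergence,
the measures (0.1) converge in total variation, together with all moments.

\hd{1.2. Vector fields.} Let $V$ be regular. We put $\partial_y=\partial/\partial\phi(y)$
for free $y$, $\partial_y=0$ for pinned $y$, and $|\partial F|^2=\sum_y|\partial_yF|^2$.
Write $V'_e=V'(\nabla_e\phi)$ and $V''_e=V''(\nabla_e\phi)$. A \textit{vector field} is a
family $U=(U_x)$ of functions of $\phi$ with $\E(U_x^2+|\partial U_x|^2)<\infty$ and $U_x=0$
for pinned $x$. We put
$$
\begin{aligned}
\partial^*U&=\sum_x(U_x\partial_xH-\partial_xU_x),\\
\fe_x(U)&=|\partial U_x|^2+\tfrac12\sum_{e\ni x}V''_e|\nabla_eU|^2,\qquad
\cE(U)=\sum_x\E\,\fe_x(U),\\
\fq_x(U)&=\sum_y\partial_yU_x\,\partial_xU_y+\tfrac12\sum_{e\ni x}V''_e|\nabla_eU|^2.
\end{aligned}
$$
Integration by parts gives
$$
\E[F\partial^*U]=\sum_x\E[U_x\partial_xF],\qquad
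\cQ(U):=\E(\partial^*U)^2=\sum_x\E\,\fq_x(U)\le\cE(U).
\eqno(1.2)
$$
For $B\subset\Lambda$, let $\cG_B$ be the $\sigma$-algebra generated by the heights outside
$B$. If $U$ is supported in $B$, then (1.2) holds also conditionally on $\cG_B$. In
particular, $\E[\partial^*U\mid\cG_B]=0$.

\hd{Proposition 1.2} ([HS]; see also [NS]). {\it For $F=\sum_xh(x)\phi(x)$ there is a vector
field $W$ such that}
$$
\Var F=\cE(W)=\sum_xh(x)\,\E W_x.
\eqno(1.3)
$$

Here $W=\partial v$, where $\partial^*\partial v=F$. Note that $\E F=0$ by evenness.

\hd{1.3. Log-concave measures.} The measure (0.1) and its conditional measures are
log-concave. By Pr\'ekopa's theorem, so are their marginals. We put
$T_B=\sum_{x\in B}\Var(\phi(x)\mid\cG_B)$. The Poincar\'e constant of a log-concave measure is
at most an absolute constant times the trace of its covariance [KLS], [Bo]. Thus
$$
\Var(F\mid\cG_B)\le C\,T_B\,\E[\,|\partial F|^2\mid\cG_B].
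\eqno(1.4)
$$

\hd{1.4. Gradient Gibbs measures.} A measure on gradient configurations in $\Z^d$ is Gibbs if
its conditional laws in finite sets have densities proportional to $e^{-H}$. Its specific free
energy is the limit, per site, of the mean energy in a cube minus the differential entropy of
the gradients in this cube. We use Sheffield's variational principle and his uniqueness
theorem for real heights [Sh, Chapters 6 and 8], together with the ergodic decomposition
[Sh, Chapter 3].

\hd{Theorem 1.3} ([Sh]). {\it Let $V$ be admissible. There is exactly one ergodic gradient
Gibbs measure $\mu$ of slope zero with finite specific free energy. A shift-invariant gradient
Gibbs measure with finite specific free energy, almost all of whose ergodic components have
slope zero, coincides with $\mu$.}

\smallskip
By uniqueness, $\mu$ is invariant under the symmetries of the lattice. Theorem 1.3 is not
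needed for (0.3).

\section*{\S 2. Properties of the gradients}

By a \textit{forest} we mean a finite set of edges which contains no cycle after all pinned
sites have been identified. The entropy argument below is related to [BoM].

\hd{Lemma 2.1.} {\it Let $V$ be admissible, and let $e_1,\dots,e_k$ be a forest. Then the
joint density $f$ of $\nabla_{e_1}\phi,\dots,\nabla_{e_k}\phi$ satisfies}
$$
f(s_1,\dots,s_k)\le(6d)^k\prod_{i=1}^ke^{-V(s_i)}.
\eqno(2.1)
$$

\hd{Proof.} By approximation, we may take $V$ regular. By Pr\'ekopa's theorem,
$f=\varphi\prod_ie^{-V(s_i)}$ with an even log-concave function $\varphi$. Hence
$\varphi\le\varphi(0)=f(0)$, and it suffices to estimate $f(0)$.

For $k=1$ the function $\varphi$ is nonincreasing in $|s|$, while $|V'|$ is nondecreasing.
By Chebyshev's integral inequality, $\E|V'_e|\le\int|V'|e^{-V}=2$ for every edge.
Let $p_x$ be the conditional density of $\phi(x)$ given all other heights. It is unimodal,
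whence
$$
2\max p_x=\int|p_x'|=\E[\,|\partial_xH|\mid\cG_{\{x\}}],\qquad \E\max p_x\le2d.
$$
By Jensen's inequality, the conditional differential entropy of $\phi(x)$ given all other
heights is at least $-\log(2d)$.

Root each tree of the forest, at the pinned vertex if the tree contains it. Let $x_i$ be the
endpoint of $e_i$ farther from the root. These are distinct free sites. Given the remaining
heights, the map $(\phi(x_i))_i\mapsto(\nabla_{e_i}\phi)_i$ is affine with determinant $\pm1$.
Conditioning decreases entropy. So, by the chain rule, $-\int f\log f\ge-k\log(2d)$.
On the other hand, $u=-\log f$ is convex, and
$$
-\int f\log f-u(0)\le\int s\cdot\nabla u(s)\,f(s)\,ds=k.
$$
Thus $\log f(0)\le k+k\log(2d)\le k\log(6d)$. $\bullet$

\hd{Corollary 2.2.} {\it Let $V$ be regular.

$1^\circ$. If $6d\delta\le1$, then the probability that $|\nabla_e\phi|>t(\delta)$ on each of
$k$ given edges is at most $(6d\delta)^{k/4d}$.

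$2^\circ$. If $B\subset\Lambda$ lies in a ball of radius $r\ge1$, then
$\|T_B\|_p\le C_pr^{d+2}$ for all $p<\infty$.}

\hd{Proof.} In $1^\circ$ we may assume that each edge has a free endpoint. Then the edges meet
at least $k/2d$ free sites, and so they contain a forest with at least $k/4d$ edges. It remains
to apply (2.1). Next, (2.1) and Lemma 1.1 give $\|\nabla_e\phi\|_p\le C_p$. If $z$ is adjacent
to the ball, then $T_B\le\sum_{x\in B}\E[(\phi(x)-\phi(z))^2\mid\cG_B]$. This implies
$2^\circ$. $\bullet$

\section*{\S 3. The energy inequality. Estimate of the variance}

In Subsections 3.1--3.3, $V$ is regular, $W$ is an arbitrary vector field, and
$\fe_x=\fe_x(W)$.

\hd{3.1. Good sites.} Let $m\ge5$ be an integer, to be fixed in Lemma 3.2, and let
$t=t(m^{-2d})$. A site $y\in\Z^d$ is \textit{good} for $\phi$ if
$$
|\nabla_e\phi|\le t\ \ \text{for all edges having an endpoint $z$ with}\ \dist(z,y)<m,
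\eqno(3.1)
$$
$$
|\phi(z)-\phi(y)|\le t(m-4)\ \ \text{whenever}\ \dist(z,y)=m.
\eqno(3.2)
$$
Otherwise $y$ is \textit{bad}. Near a good site the surface can be deformed so that a given
edge feels the curvature of $V$.

\hd{Lemma 3.1.} {\it Let $B=\{z\in\Lambda:\dist(z,y)<m\}$, and let $e=\{x,x'\}$ be an edge
containing $y$. Then}
$$
\E[\one_{\{y\ \mathrm{good}\}}|\nabla_eW|^2\mid\cG_B]\le C_m\,\E[\fe_x+\fe_{x'}\mid\cG_B].
$$

\hd{Proof.} We may assume that $x$ is free, and that the heights outside $B$ are those of some
configuration $\phi$ for which $y$ is good. Let $n$ be the distance from $y$ to the pinned set.
If $n>m$, put $b=\phi(y)$. If $n\le m$, let $b$ be the point of $[-t(n-2)_+,t(n-2)_+]$ nearest
to $\phi(y)$. By (3.1), $|b-\phi(y)|\le2t$ in both cases.

For $\dist(z,y)\le m$, let $\phi'(z)$ be the point nearest to $\phi(z)$ in the interval with
center $b$ and radius $t(\dist(z,y)-2)_+$. Then $\phi'=0$ at pinned sites, $\phi'=b$ within
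distance $2$ of $y$, and $\phi'=\phi$ at distance $m$, by (3.2). As the median of three
$t$-Lipschitz functions, $\phi'$ satisfies (3.1).

Let $\kappa=m^{-2d}/8$, and let $a$ be as in Lemma 1.1. Denote by $\Pi$ the set of
configurations $\psi$ equal to $\phi$ outside $B$ and such that
$$
\begin{gathered}
\psi(z)-\phi'(z)\in[0,\kappa]\ \ \text{for}\ z\in B\setminus e,\\
\psi(x')-b\in[-\kappa,0],\qquad \psi(x)-\psi(x')\in[0,a].
\end{gathered}
$$
(If $x'$ is pinned, then $\psi(x')=b=0$.) On $\Pi$, we have $\psi(x)-\psi(z)\in[-2\kappa,a]$
for all neighbors $z$ of $x$. On the other edges meeting $B$, we have
$|\nabla\psi|\le t+2\kappa$. By (1.1), $V\le C_m$ on all these edges.

Let $Z$ be the integral over $\R^B$ of the product of $e^{-V}$ over the edges meeting $B$.
Keep only the edges of a spanning forest which joins $B$ to its complement. We see that
$Z\le1$. Also $Z\ge c_m|\Pi|\ge c_m$. Hence the conditional density is at least $c_m$ on $\Pi$.
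Everywhere it is at most $C_m$ times the product of $e^{-V}$ over that forest, so that
$T_B\le C_m$.

Put $F=\nabla_eW$. Consider a segment in $\Pi$ along which only $s=\psi(x)-\psi(x')$ varies.
Since $\int_0^aV''=V'(a)\ge1$ and $a\le1$, on this segment we have
$$
\int_0^aF^2ds\le2\min F^2+2\int_0^a|\partial_xF|^2ds
\le2\int_0^a\bigl(V''(s)F^2+|\partial_xF|^2\bigr)ds.
$$
Put $\fE=\E[\fe_x+\fe_{x'}\mid\cG_B]$ and $\overline F=\E[F\mid\cG_B]$. We have shown that
$\int_\Pi F^2\le C_m\fE$. By (1.4), $\Var(F\mid\cG_B)\le C_m\fE$. Therefore,
$$
|\Pi|\,\overline F^{\,2}\le2\int_\Pi F^2+2\int_\Pi(F-\overline F)^2\le C_m\fE,
$$
and $\E[F^2\mid\cG_B]\le C_m\fE$. $\bullet$

\hd{3.2. Contours.} Given an edge $e$, let $\Delta_r$ be the ball of radius $r$ centered at one
of its endpoints. A \textit{contour of size} $r$ around $e$ is a pair $(D,\Sigma)$ of subsets of
$\Delta_{r-2m}$ such that $e\subset D$, $\partial D\subset\Sigma$, and $\Sigma$ is a connected
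set of good sites.

\hd{Lemma 3.2.} {\it One can choose $m=m(d)$ so that a contour of size $r$ around $e$ exists
with probability at least $1-Ce^{-cr}$.}

\hd{Proof.} Choose $\delta_0$ with $(6d\delta_0)^{1/8d}\le1/4$, and put $t_0=t(\delta_0)$.
For large $m$, Lemma 1.1 gives $t-t_0\ge\delta_0/4$ and $t\le1+2d\log m$. Hence
$(t-t_0)m/2\ge4t$. Fix a shortest path for each pair of sites at distance $m$. If (3.1) holds
and (3.2) fails, then $|\nabla\phi|>t_0$ on at least half of the edges of the corresponding path.

Tile $\Z^d$ by cubes of side $m$, and call a cube bad if it contains a bad site. A bad cube has
a \textit{witness} within distance $m$ of it. This is either an edge with $|\nabla\phi|>t$, or a
forest of at least $m/8d$ edges with $|\nabla\phi|>t_0$, lying on one of at most $Cm^{2d}$ fixed
paths. The sum of the bounds given by (2.1) over all possible witnesses of a cube is at most
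$$
\pi_m=Cm^d\,m^{-2d}+Cm^{2d}\,2^m\,4^{-m},
$$
and $\pi_m\to0$ as $m\to\infty$. Among any $k$ cubes there are at least $9^{-d}k$ whose
witnesses have no common sites, and the union of such witnesses is a forest. By (2.1), all the
$k$ cubes are bad with probability at most $\pi_m^{9^{-d}k}$.

Call two cubes $*$-adjacent if their indices differ by at most $1$ in each coordinate. Let
$\mathcal K$ consist of the cubes meeting $e$ and of all cubes joined to them by $*$-paths of bad
cubes. Fix $m$ so large that $\pi_m$ compensates for the exponential number of $*$-connected sets
of given cardinality. Then the diameter of $\mathcal K$ has an exponential tail. Let $\mathcal U$
be the infinite nearest-neighbor component of the complement of $\mathcal K$. The cubes of
$\mathcal U$ which are $*$-adjacent to $\mathcal K$ are not bad, and they form a nearest-neighbor
connected set (see [Ti]). Take their union for $\Sigma$, and the union of the cubes outside
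$\mathcal U$ for $D$. $\bullet$

\hd{3.3. The energy inequality.} Inside a contour we use the following substitute for the
maximum principle. It involves no information on $V''$.

\hd{Lemma 3.3.} {\it Let $\emptyset\ne D\subset B\subset\Lambda$. Put
$\overline W=\E[W\mid\cG_B]$ and $\fE=\sum_{z\in D\cup\partial D}\E[\fe_z\mid\cG_B]$. Then}
$$
\max_D\overline W\le\max_{\partial D}\overline W+C|B|\,(T_B\fE)^{1/2}.
$$

\hd{Proof.} All expectations here are conditional on $\cG_B$. Let $W^*=\max_{\partial D}W$.
Put $U_z=(W_z-W^*)_+$ for $z\in D$, and $U_z=0$ otherwise. Then $|\nabla_eU|\le|\nabla_eW|$ for
every edge, including the edges which leave $D$. Also
$|\partial U_z|\le|\partial W_z|+\max_{y\in\partial D}|\partial W_y|$. Hence
$\E(\partial^*U)^2\le C|B|\fE$, by (1.2). Again by (1.2), for $z\in D$ we have
$$
\E U_z=\E[(\phi(z)-\E\phi(z))\,\partial^*U]\le C(T_B|B|\fE)^{1/2}.
$$
By (1.4),
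$$
\E W^*\le\max_{\partial D}\overline W+\sum_{y\in\partial D}\E|W_y-\overline W_y|
\le\max_{\partial D}\overline W+C|B|(T_B\fE)^{1/2}.
$$
It remains to note that $W_z\le W^*+U_z$. $\bullet$

\hd{Theorem 3.4.} {\it Let $d\ge2$, let $V$ be regular, and let $\Z^d\setminus\Lambda$ be
connected. Then every vector field $W$ satisfies}
$$
\sum_e\|\nabla_eW\|_{3/2}^2\le C\,\cE(W).
\eqno(3.3)
$$

\hd{Proof.} Fix $e$ and $r$. Put $B=\Delta_r\cap\Lambda$, $\overline W=\E[W\mid\cG_B]$, and
$\fE=\sum_{z\in\Delta_r}\E[\fe_z\mid\cG_B]$. Let $\mathcal A_r\in\cG_B$ be the event that
$T_B\le r^{d+3}$ and that a contour of size $r$ exists with conditional probability at least
$1/2$. By Corollary 2.2 and Lemma 3.2, $\PP(\mathcal A_r^c)\le C_pr^{-p}$ for every $p$.

Fix heights outside $B$ for which $\mathcal A_r$ occurs. By (1.4),
$$
\E[(W_z-\overline W_z)^2\mid\cG_B]\le Cr^{d+3}\fE,\qquad z\in\Delta_r.
\eqno(3.4)
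$$
Consider the sum of $|\nabla_{e'}\overline W|^2$ over the edges $e'\subset\Delta_{r-2m}$ with good
endpoints. By Lemma 3.1 and (3.4), its conditional expectation is at most $Cr^C\fE$. So there is a
configuration in $B$ which has a contour $(D,\Sigma)$ and for which this sum is at most $Cr^C\fE$.
The function $\overline W$ does not depend on the configuration in $B$, and $\Sigma$ is connected.
Hence the oscillation of $\overline W$ on $\Sigma$ is at most $Cr^C\fE^{1/2}$.

If $D$ contains a pinned site, then so does $\partial D$, because the pinned set is connected and
infinite. At all such sites $\overline W=0$. Consequently, each value of $\overline W$ on
$(D\setminus\Lambda)\cup\partial(D\cap\Lambda)$ is also attained on $\Sigma$. Apply Lemma 3.3 to
$\pm W$ and the set $D\cap\Lambda$. We obtain $|\nabla_e\overline W|\le Cr^C\fE^{1/2}$. Together
with (3.4), this gives
$$
\E[\one_{\mathcal A_r}|\nabla_eW|^2]\le Cr^C\sum_{z\in\Delta_r}\E\,\fe_z.
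$$
Split the probability space according to the first $r=2^j$ for which $\mathcal A_r$ occurs.
By H\"older's inequality, for every $p$ we have
$$
\|\nabla_eW\|_{3/2}\le C_p\sum_{j\ge0}2^{j(C-p/6)}
\Bigl(\sum_{z\in\Delta_{2^j}}\E\,\fe_z\Bigr)^{1/2}.
$$
Take $p$ large, square, and sum over $e$. This proves (3.3). $\bullet$

\hd{3.4. Estimate of the variance.} The next theorem is \textit{our first main result}.

\hd{Theorem 3.5.} {\it Let $d\ge2$, let $V$ be admissible, and let $\Lambda$ be a finite set with
connected complement. Then {\rm(0.3)} holds for every $h:\Lambda\to\R$. The constant $C$ depends
only on $d$.}

\hd{Proof.} By approximation, we may take $V$ regular. Let $W$ be the field from (1.3), and let
$v$ be the variance in question. By (3.3),
$$
v^2=\langle h,\E W\rangle^2\le\langle h,G_\Lambda h\rangle\sum_e|\nabla_e\E W|^2
\le C\langle h,G_\Lambda h\rangle\,v.\quad\bullet
$$

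The standard bounds for $G_\Lambda(x,x)$ give the following corollary. It applies, after
rescaling, to the potential (0.2).

\hd{Corollary 3.6.} {\it Under the assumptions of Theorem {\rm3.5}, $\Var\phi(x)\le C$ if $d\ge3$,
and $\Var\phi(x)\le C\log(2+\dist(x,\Z^d\setminus\Lambda))$ if $d=2$.}

\section*{\S 4. Smoothing over clusters}

For a hard-core potential, a nonconstant deterministic vector field has infinite energy. We now
correct such fields so that their energy is bounded uniformly over regular $V$.

\hd{4.1. The smoothing operator.} Let $V$ be regular. For a small $\delta_1=\delta_1(d)$, put
$t_1=t(\delta_1)$, $t_2=t(\delta_1/2)$, and
$$
p_e=\min\Bigl\{1,\ \frac{(\max_{e'\cap e\ne\emptyset}|\nabla_{e'}\phi|-t_1)_+}{t_2-t_1}\Bigr\}.
$$
By (1.1), $p_e$ is a Lipschitz function of $\phi$ with constant $C$. Let $\cC(x)$ be the component
of $x$ in the graph $\{e:p_e>0\}$. Let $\rho_x$ be the least integer such that all clusters
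$\cC(z)$ with $\dist(z,x)\le2$ lie within distance $\rho_x-3$ of $x$. The event $\{\rho_x\le w\}$
depends only on the gradients in the ball of radius $w$ about $x$.

A self-avoiding path of $n$ edges with $p_e>0$ touches at least $n/4d$ edges with
$|\nabla\phi|>t_1$. There are at most $C^n$ choices of the path and these edges. By
Corollary 2.2, we can fix $\delta_1$ so that
$$
\PP(\rho_x>n)\le Ce^{-cn}.
\eqno(4.1)
$$

Let $A\subset\Lambda$, and let $f:\Z^d\to\R$ vanish outside $A$. Given $\phi$, open the edges
independently with probabilities $p_e$. Replace $f$ on each open cluster by its mean value over the
cluster if the cluster lies in $A$, and by $0$ otherwise. Let $(P_Af)_x$ be the expectation of the
resulting value at $x$ with respect to this auxiliary percolation. Then $P_Af$ is a Lipschitz vector
field supported in $A$, with values in $[\min f,\max f]$.

\hd{Lemma 4.1.} {\it Let $|\nabla_ef|\le1$ for all $e$, and let $P=P_A$.

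$1^\circ$. We have $|(Pf)_x-f(x)|\le2\rho_x$ and $|\nabla_ePf|\le C\rho_x$ for $e\ni x$. Moreover,
$\nabla_ePf=0$ unless $|\nabla_{e'}\phi|<t_2$ for all edges $e'$ meeting $e$.

$2^\circ$. Almost everywhere, $|\partial_y(Pf)_x|\le C\min\{\rho_x,\rho_y\}$, and this derivative
vanishes unless $\dist(x,y)\le\min\{\rho_x,\rho_y\}$.}

\hd{Proof.} The open cluster of $x$ is contained in $\cC(x)$. If it leaves $A$, it contains a zero
of $f$. So the new value at $x$ always differs from $f(x)$ by at most the diameter of $\cC(x)$.
An edge with $p_e=1$ is always open. This proves $1^\circ$.

Next, $(Pf)_x$ is affine in each $p_e$. Almost everywhere, $\partial_yp_e\ne0$ only if $p_e>0$ and
$\dist(y,e)\le1$. For such an edge, the derivative of $(Pf)_x$ in $p_e$ vanishes unless
$e\subset\cC(x)$, and is at most twice the diameter of $\cC(x)$. This proves $2^\circ$. $\bullet$

\smallskip
Let $x$ be free, and orient the edges at $x$ towards $x$. Suppose that a function $F$ vanishes
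whenever some edge at $x$ has $|\nabla\phi|\ge t_2$. For $e\ni x$, integration by parts and (1.1) give
$$
\E[V''_eF]=\E[V'_e(F\partial_xH-\partial_xF)],\qquad
|\E[V''_eF]|\le C\,\E(|F|+|\partial_xF|).
\eqno(4.2)
$$

\hd{4.2. Local functions.} For $f$ as in Lemma 4.1, with the same orientation of edges, we put
$$
\begin{aligned}
j_x(f)&=\tfrac12\sum_{e\ni x}V'_e\,\nabla_ePf-\partial_x(Pf)_x,\\
q_x(f)&=\sum_y\partial_y(Pf)_x\,\partial_x(Pf)_y
+\tfrac12\sum_{e\ni x}V'_e\bigl(|\nabla_ePf|^2\partial_xH-\partial_x|\nabla_ePf|^2\bigr).
\end{aligned}
$$
By Lemma 4.1 and (4.2), we have $|j_x(f)|+|q_x(f)|\le C\rho_x^C$ and
$$
\partial^*Pf=\sum_xj_x(f),\qquad \E\,\fq_x(Pf)=\E\,q_x(f)\ \ \text{for}\ x\in\Lambda.
\eqno(4.3)
$$
Suppose that the ball of radius $w$ about $x$ lies in $A$. Then $j_x(f)\one_{\{\rho_x\le w\}}$ and
$q_x(f)\one_{\{\rho_x\le w\}}$ are a linear and a quadratic form in the increments of $f$ in this
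ball. Their coefficients are bounded functions of the gradients of $\phi$ in the ball, and do not
depend on $A$ or $\Lambda$. If $f$ is affine with slope $\xi$ in the ball, we write these forms as
$\xi\cdot j_x^w$ and $\xi\cdot q_x^w\xi$. Here $j_x^w$ is a vector and $q_x^w$ is a symmetric matrix.

Let $R\ge9$ be an integer, $w=\lfloor\sqrt R\rfloor$, and $B=B(z)=z+\{0,\dots,R-1\}^d$. Define
$$
\begin{aligned}
J_B&=\sum_{\dist(x,B)\le w}\bigl(j_x^w-\E[j_x^w\mid\cG_B]\bigr),\\
\mathbf g_R(z)&=R^{-d}\Bigl(\sum_{x\in B}q_x^w-J_B\otimes J_B\Bigr).
\end{aligned}
\eqno(4.4)
$$
These are functions of the gradients within distance $2w$ of $B$, bounded by $C_R$. Moreover,
$\E[J_B\mid\cG_B]=0$ and $\|J_B\|_2\le CR^d$.

\hd{Lemma 4.2.} {\it Let $f$ be as in Lemma {\rm4.1}. Suppose that $A$ contains the
$2w$-neighborhood of $B$, and that in this neighborhood the increments of $f$ differ from those of
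$\xi\cdot x$ by at most $\beta$. If $F\in L_2$ and $\E[F\mid\cG_B]=0$, then}
$$
\bigl|\E[F(\partial^*Pf-\xi\cdot J_B)]\bigr|\le CR^d(\beta+e^{-cw})\|F\|_2.
$$

\hd{Proof.} In (4.3), replace $j_x(f)$ by $j_x(f)\one_{\{\rho_x\le w_x\}}$, where
$w_x=\max\{w,\dist(x,B)-1\}$. By (4.1), the total error in $L_2$ is at most
$C\sum_xe^{-cw_x}\le CR^de^{-c'w}$. The terms with $\dist(x,B)>w$ are now $\cG_B$-measurable, and
hence orthogonal to $F$. So are the conditional expectations in (4.4). Each remaining term differs
from $\xi\cdot j_x^w$ by at most $C\beta\rho_x^C$. $\bullet$

\section*{\S 5. Smoothing in Steklov's sense. The effective coefficient}

\hd{5.1. Statement of the problem.} Let $\cO\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain
with connected exterior.

\hd{Condition 5.1.} {\it The sets $\Lambda_\eps\subset\Z^d$ have connected complements. For every
compact $\mathcal K\subset\cO$ and every open $\mathcal U\supset\overline\cO$, we have
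$\mathcal K\cap\eps\Z^d\subset\eps\Lambda_\eps\subset\mathcal U$ for small $\eps$.}

\smallskip
For convex $\cO$ one can take $\Lambda_\eps=\Z^d\cap\eps^{-1}\cO$. In general, it suffices to fill
the holes of this set. Under Condition 5.1, $\eps^d|\Lambda_\eps|\to|\cO|$, and only $o(\eps^{-d})$
sites lie within a fixed distance of $\partial\Lambda_\eps$.

Fix an admissible $V$, and let $\eps\to0$ along a sequence. By Subsection 1.1, we can choose regular
potentials $V_\eps\to V$ such that the measures (0.1) in $\Lambda=\Lambda_\eps$ for $V_\eps$ and for
$V$ are within $\eps$ of each other in total variation. \textit{From now on, $\E$ and the objects of
{\rm\S4} correspond to $V_\eps$ and $\Lambda_\eps$.} The measure $\mu$ is that of Theorem 1.3 for $V$.
A function is called \textit{local} if it depends on finitely many gradients.

\hd{Lemma 5.2.} {\it For every bounded measurable local function $F$ we have}
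$$
\eps^d\sum_{x\in\Lambda}\E F(\tau_x\phi)\to|\cO|\,\mu(F).
$$

\hd{Proof.} We may use $V$ in place of $V_\eps$. Average the law of $\tau_x\phi$ over $x\in\Lambda$.
Consider the gradients along a spanning tree of a fixed cube; they determine all gradients in the
cube. Up to a part of vanishing mass, their averaged law has a density bounded by the right-hand side
of (2.1). So, along a subsequence, the averaged laws converge on all bounded measurable local
functions.

The limit is shift-invariant. It is Gibbs, since the Gibbs property is an identity between
expectations of such functions. It satisfies (2.1), and therefore has finite specific free energy.
By Theorem 3.5, $\E(\phi(x)-\phi(y))^2\le C\dist(x,y)$, and this bound passes to the limit. By the
ergodic theorem, almost all ergodic components have slope zero. Thus the limit is $\mu$. $\bullet$

\hd{5.2. Steklov averages.} For a random function $F$ on $\Z^d$, we put
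$$
S_KF(x)=K^{-d}\sum_{z\in\{0,\dots,K-1\}^d}F(x+z),\qquad
\nn{F}_p=\Bigl(\eps^d\sum_x\E|F(x)|^p\Bigr)^{1/p}.
$$
The operator $S_K$ is a contraction in these norms and commutes with $\nabla$. Also,
$$
\nn{F-S_KF}_p\le CK\nn{\nabla F}_p,\qquad \nn{\nabla S_KF}_p\le CK^{-1}\nn{F}_p.
\eqno(5.1)
$$
For a local function $F$, the symbol $S_KF$ denotes the Steklov average of $x\mapsto F(\tau_x\phi)$
at $x=0$.

\hd{Lemma 5.3.} {\it Let $F_\eps$ be functions of a fixed finite set of gradients such that
$|F_\eps|\le1$ and $F_\eps\to F$ $\mu$-almost everywhere. Let $b(x)$ be random weights, depending on
$\eps$, with $|b|\le1$ and $\limsup_\eps\nn{\nabla b}_1\le\kappa$. Then, for every $K$,
$$
\limsup_{\eps\to0}\Bigl|\eps^d\sum_{x\in\Lambda}\E\bigl[b(x)(F_\eps(\tau_x\phi)-\mu(F))\bigr]\Bigr|
\le CK\kappa+|\cO|\,\mu(|S_KF-\mu(F)|).
$$
The last term tends to zero as $K\to\infty$.}

\hd{Proof.} Applying Lemma 5.2 to $\sup_{\eps\le\eps_0}|F_\eps-F|$ and letting $\eps_0\to0$, we may
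replace $F_\eps$ by $F$. Next replace $F$ by $S_KF$. After summation by parts, the error is at most
$CK\nn{\nabla b}_1+o(1)$. Now apply Lemma 5.2 to $|S_KF-\mu(F)|$. The last assertion is the ergodic
theorem for $\mu$. $\bullet$

\smallskip
The next statement is a version of the mean ergodic theorem in uniformly convex spaces.

\hd{Lemma 5.4.} {\it Let $F=F_\eps$ be random functions with $\nn{F}_{3/2}\le C$. Then, along a
subsequence,}
$$
\lim_{K,N\to\infty}\ \limsup_{\eps\to0}\ \nn{S_KF-S_NF}_{3/2}=0.
$$

\hd{Proof.} Choose a subsequence along which $n_K=\lim_\eps\nn{S_KF}_{3/2}$ exists for every $K$.
By (5.1), the operator $S_KS_L-S_L$ has norm at most $CK/L$. Hence $\limsup_Ln_L\le n_K$, and so $n_K$
has a limit $n_\infty$. For the same reason,
$$
\liminf_{\eps\to0}\nn{\tfrac12(S_KF+S_NF)}_{3/2}\ge n_L-C(K+N)/L.
$$
The right-hand side tends to $n_\infty$ as $L\to\infty$. It remains to use the uniform convexity of
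$L_{3/2}$. $\bullet$

\hd{5.3. The effective coefficient.} For fixed $R$, the functions $q_0^w$ and $J_{B(0)}$ built from
$V_\eps$ are uniformly bounded. They converge $\mu$-almost everywhere to the functions given by the
same formulas for $V$. Indeed, $t_1$ and $t_2$ converge. The derivative of the potential enters only on
$[-t_2,t_2]$, where it converges almost everywhere. The conditional expectations in (4.4) converge by
dominated convergence. Thus Lemma 5.3 applies to these functions and to $\mathbf g_R$.

By the lattice symmetries, the $\mu$-expectations of the limits are scalar matrices. We write
$$
\mu(q_0^w)=\overline q_R\,I,\qquad \mu(J_B\otimes J_B)=R^d\,\Gamma_R\,I,\qquad
g_R=\overline q_R-\Gamma_R,
$$
so that $\mu(\mathbf g_R)=g_RI$. By (4.1), $|\overline q_R|\le C$. We define the \textit{effective
coefficient} by
$$
g^0=\liminf_{R\to\infty}g_R.
\eqno(5.2)
$$
It depends only on $V$ and $d$, and $g^0\le C$. Its positivity is proved in Subsection 6.2.

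\section*{\S 6. Results in a bounded domain}

\hd{6.1.} For a bounded continuous function $h$ on $\R^d$, put
$$
\Phi_\eps(h)=\eps^{d/2+1}\sum_{x\in\Lambda_\eps}h(\eps x)\phi(x).
$$
The following theorem is \textit{our second main result}.

\hd{Theorem 6.1.} {\it Let $V$ be admissible. Let $\cO\subset\R^d$, $d\ge2$, be a bounded Lipschitz
domain with connected exterior, and let the sets $\Lambda_\eps$ satisfy Condition {\rm5.1}. Let $\phi$
have the law {\rm(0.1)} with potential $V$ in $\Lambda_\eps$. Then $g^0\in(0,\infty)$, and, as
$\eps\to0$, $\Phi_\eps(h)$ converges in distribution and with all moments to the centered normal law
with variance}
$$
\sigma^2=\frac1{g^0}\int_\cO h\,(-\Delta_\cO)^{-1}h
=\max_{u\in H_0^1(\cO)}\int_\cO\bigl(2hu-g^0|\nabla u|^2\bigr).
\eqno(6.1)
$$

\hd{Corollary 6.2.} {\it Under the assumptions of Theorem {\rm6.1}, the random distributions
$\Phi_\eps$ converge in law in $H^{-s}(\R^d)$, $s>d/2$, to $(g^0)^{-1/2}$ times the Dirichlet Gaussian
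free field in $\cO$.}

\hd{Proof.} By Theorem 3.5 and the Friedrichs inequality,
$$
\E\,\Phi_\eps(h)^2\le C\sup|h|^2.
\eqno(6.2)
$$
Taking $h(x)=e^{ik\cdot x}$, we see that $\E\|\Phi_\eps\|^2_{H^{-s}}\le C_s$ for all $s>d/2$. The
supports are uniformly bounded, so the laws are tight. Theorem 6.1 identifies the limit. $\bullet$

\hd{6.2. An approximate integration by parts.} We turn to the proof of Theorem 6.1. We work with
$V_\eps$, as agreed in Subsection 5.1, and write $\Phi=\Phi_\eps(h)$. The bound (6.2) holds for
$V_\eps$ as well.

\hd{Lemma 6.3.} {\it Let $f\in C_0^\infty(\cO)$. For every $R$ there are random variables
$\Xi=\Xi_{\eps,R}$ such that
$$
\E[\Xi\,\psi(\Phi)]-\E\psi'(\Phi)\int_\cO hf\to0,\qquad \eps\to0,
\eqno(6.3)
$$
for every $\psi\in C^1(\R)$ with bounded derivative, and
$$
\limsup_{\eps\to0}\E\,\Xi^2\le g_R\int_\cO|\nabla f|^2+\omega_R.
\eqno(6.4)
$$
Here $\omega_R$ depends on $f$ and tends to zero as $R\to\infty$.}

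\hd{Proof.} We may assume that $f\ne0$. Put $\ell=P_\Lambda f_\eps$, where
$f_\eps(x)=\eps^{-1}f(\eps x)$, and let $R'=R+3w$. Consider the cubes $B=B(z)$ with
$z\in z_0+R'\Z^d$ and $\nabla f(\eps z)\ne0$. For small $\eps$ they are far from the pinned sites. Put
$$
\zeta_B=\nabla f(\eps z)\cdot J_B,\qquad
\Xi=\eps^{d/2}\Bigl(\partial^*\ell-\sum_B\zeta_B\Bigr).
$$
We choose the shift $z_0$ so that $\sum_B\E\zeta_B^2$ is at least its average over all shifts. For
$B'\ne B$, the variable $\zeta_{B'}$ is $\cG_B$-measurable. So the variables $\zeta_B$ are mutually
orthogonal.

By (1.2) and Lemma 4.1,
$$
\eps^{d/2}\E[\psi(\Phi)\partial^*\ell]
=\E\Bigl[\psi'(\Phi)\,\eps^{d+1}\sum_xh(\eps x)\ell_x\Bigr]
=\E\psi'(\Phi)\int_\cO hf+o(1).
$$
Let $\Phi_0$ be the conditional expectation of $\Phi$ given the heights outside all the cubes. Given
these heights, the cubes are independent. Hence
$\|\Phi-\Phi_0\|_2^2\le C\eps^{d+2}R^d\sum_B\E T_B\le C_R\eps^2$. Each $\zeta_B$ is orthogonal to
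$\psi(\Phi_0)$, and $\eps^{d/2}\sum_B\zeta_B$ is bounded in $L_2$. So
$\eps^{d/2}\sum_B\E[\zeta_B\psi(\Phi)]\to0$. This proves (6.3).

By Lemma 4.2 with $F=\zeta_B$,
$$
\E\,\Xi^2\le\eps^d\cQ(\ell)-\eps^d\sum_B\E\zeta_B^2+C_fR^{2d}(\eps R+e^{-cw}).
$$
If $x$ is farther than $w$ from the pinned set, then (4.1) and (4.3) give
$$
\E\,\fq_x(\ell)=\nabla f(\eps x)\cdot\E q_x^w\,\nabla f(\eps x)+O(\eps w+e^{-cw}).
$$
The remaining sites contribute $o(\eps^{-d})$ to $\cQ(\ell)$, by (4.2). Now use the choice of $z_0$ and
Lemma 5.3 with $\kappa=0$. We obtain
$$
\limsup_{\eps\to0}\E\,\Xi^2
\le\bigl(\overline q_R-(R/R')^d\Gamma_R\bigr)\int_\cO|\nabla f|^2+C_fR^{2d}e^{-cw}.
$$
The left-hand side is nonnegative, so $\Gamma_R$ stays bounded as $R\to\infty$. Since $R/R'\to1$, this
implies (6.4). $\bullet$

\smallskip
Take $h=f\ne0$ and $\psi(s)=s$. Relations (6.2)--(6.4) and the Cauchy inequality show that $g^0>0$.

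\hd{6.3. The upper bound for the variance.} Here we apply the scheme described in
Subsection 0.4.

\hd{Lemma 6.4.} {\it We have $\limsup_{\eps\to0}\E\,\Phi^2\le\sigma^2$.}

\hd{Proof.} \textit{Step} 1. \textit{Reduction.} Let $W$ be the field from Proposition 1.2 for
$\eps^{-d/2}\Phi$. Then
$$
\E\,\Phi^2=\eps^d\cE(W)=\eps^d\sum_xh(\eps x)\,\eps\,\E W_x\le C.
$$
By Theorem 3.4, $\nn{\nabla W}_{3/2}\le C$, and the multilinear interpolations of the functions
$\eps x\mapsto\eps\E W_x$ are bounded in $H^1(\R^d)$. Take a subsequence realizing the upper limit.
Passing to a further subsequence, we may assume that these interpolations converge weakly to some
$u\in H_0^1(\cO)$ and that Lemma 5.4 holds for $\nabla W$. Then $\E\,\Phi^2\to\int hu$. It suffices to
prove that
$$
\lim_{\eps\to0}\eps^d\cE(W)\ge g^0\int_\cO|\nabla u|^2.
\eqno(6.5)
$$
Indeed, (6.5) implies that $\lim\E\,\Phi^2\le\int(2hu-g^0|\nabla u|^2)\le\sigma^2$.

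Fix $M\ge1$. We use further parameters $\gamma\in(0,1)$ and $K\le R\le N$, with $\gamma R\ge1$. Limits
are taken in the following order: $\eps\to0$; $N\to\infty$; $R\to\infty$ along a sequence with
$g_R\to g^0$; $K\to\infty$; $\gamma\to0$. In this proof, $o(1)$ denotes a quantity which vanishes in
this iterated limit. Let $\Lambda'$ be the set of $z$ such that the $2R$-neighborhood $A$ of $B=B(z)$
lies in $\Lambda$. For a quantity $F$ depending on $z$, put $\Av F=\eps^d\sum_{z\in\Lambda'}F(z)$.

\smallskip
\textit{Step} 2. \textit{The first order approximation.} Define the smoothed slope and its truncation by
$$
\widehat\xi=S_N\nabla W(z),\qquad \chi=\min\{1,(2-|\widehat\xi|/M)_+\},\qquad \xi=\chi\,\widehat\xi.
$$
Then $|\xi|\le2M$. Each component of $\widehat\xi$ equals $N^{-1}$ times the difference of the averages
of $W$ over two faces of a cube. Hence
$$
\Av\beta^2\le CN^{-2}\eps^d\cE(W)\le CN^{-2},\qquad
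\beta:=\bigl\||\partial\chi|+|\partial\xi|\bigr\|_2.
\eqno(6.6)
$$
We denote by $\mathfrak r$ any quantity bounded by $C_{M,R}(\beta+\beta^2)$. By (6.6),
$\Av|\mathfrak r|\le C_{M,R}/N$, so such terms are negligible.

Let $\lambda:\Z^d\to\R^d$ vanish outside $A$ and satisfy $|\lambda|\le CR$, $|\nabla\lambda|\le C$.
Within distance $R$ of $B$, let $\lambda(x)$ be the position of $x$ relative to the center of $B$. Put
$\ell=P_A\lambda$, componentwise. Our first order approximation is the vector field
$$
L_x=\xi\cdot\ell_x.
$$
Let $W_B$ be the mean value of $W_x$ over $x\in B$, and let $\mathcal T$ be the truncation of a real
number at the levels $\pm2dMR$. For $x\in B$, put
$$
\widetilde W_x=\chi\,\mathcal T(W_x-W_B),\qquad X_x=\widetilde W_x-L_x.
$$
The \textit{discrepancy} $X$ satisfies $|X_x|\le CMR$. If $\chi\ne0$, then $\mathcal T$ does not change
$\widehat\xi\cdot\lambda(x)$. So, by Lemma 4.1,
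$$
|X_x|\le|W_x-W_B-\widehat\xi\cdot\lambda(x)|+CM\rho_x.
$$
Replace $W$ by $S_KW$ on the right, using (5.1). Then apply the $L_1$ Poincar\'e inequality in $B$ to
$S_KW-\widehat\xi\cdot\lambda$. Its gradient at $x$ is $S_K\nabla W(x)-S_N\nabla W(z)$. Using (5.1) once
more, we obtain
$$
\Av\sum_{x\in B}\E|X_x|\le\omega R^{d+1},\qquad
\omega=C\Bigl(\frac{K+M}R+\frac RN+\nn{S_K\nabla W-S_N\nabla W}_1\Bigr).
\eqno(6.7)
$$
By Lemma 5.4, $\omega$ tends to zero before the limit in $\gamma$ is taken.

\smallskip
\textit{Step} 3. \textit{The cut-off.} Let $\theta=P_B\theta_0$, where
$\theta_0(x)=\min\{1,\dist(x,\Z^d\setminus B)/(\gamma R)\}$. Put
$$
U=\theta X,\qquad Z=L+U.
$$
The field $U$ is supported in $B$. Below, $e=\{x,x'\}$ runs over the edges meeting $B$, labelled so
that $x\in B$. We estimate
$$
\cE_B(Z):=\E\Bigl[\sum_{x\in B}|\partial Z_x|^2+\sum_eV''_e|\nabla_eZ|^2\Bigr].
$$
We have
$$
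\begin{aligned}
\partial Z_x&=\theta_x\partial\widetilde W_x+(1-\theta_x)\partial L_x+X_x\partial\theta_x,\\
\nabla_eZ&=\theta_{x'}\nabla_e\widetilde W+(1-\theta_{x'})\nabla_eL+X_x\nabla_e\theta,
\end{aligned}
$$
where the term with $\nabla_e\widetilde W$ is absent if $x'\notin B$. Hence
$\cE_B(Z)^{1/2}\le I_1^{1/2}+I_2^{1/2}+I_3^{1/2}$, where $I_1$, $I_2$, $I_3$ are the energies of the
three groups of terms.

Subtraction of $W_B$ does not increase $\sum_{x\in B}|\partial W_x|^2$, and $\mathcal T$ is a
contraction. So $I_1^{1/2}\le(\sum_{x\in B}\E\,\fe_x(W))^{1/2}+C_{M,R}\beta$. Each site lies in at most
$R^d$ of the cubes. Therefore,
$$
R^{-d}\Av I_1\le\eps^d\cE(W)+o(1).
$$

The terms in $I_2$ vanish unless $\dist(x,\Z^d\setminus B)\le\gamma R+\rho_x$. We bound $|\nabla_eL|$ by
$2M|\nabla_e\ell|$ and apply (4.2) with $F=(1-\theta_{x'})^2|\nabla_e\ell|^2$. By Lemma 4.1 and (4.1),
$$
I_2\le CM^2\gamma R^d+\mathfrak r.
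$$
This is the cost of the boundary layer.

For $I_3$, we apply Lemma 4.1 to $\gamma R\,\theta_0$, and (4.2) with $F=X_x^2|\nabla_e\theta|^2$. This gives
$$
I_3\le C(\gamma R)^{-2}\sum_{x\in B}\E\bigl[\rho_x^C(X_x^2+|X_x||\partial X_x|)\bigr].
$$
Here $\E[\rho_x^CX_x^2]\le C(MR)^{3/2}(\E|X_x|)^{1/2}$. Moreover,
$\Av\sum_{x\in B}\E|\partial X_x|^2\le CM^2R^d+C_{M,R}N^{-2}$. By (6.7) and the Cauchy inequality,
$$
R^{-d}\Av I_3\le C_M\gamma^{-2}(\omega^{1/2}+R^{-1})+C_{M,R}/N=o(1).
$$
Combining the three estimates, we find that
$$
R^{-d}\Av\cE_B(Z)\le\eps^d\cE(W)+o(1).
\eqno(6.8)
$$

\smallskip
\textit{Step} 4. \textit{The lower estimate in a cube.} We compute $\cQ(Z)-\cQ(L)$ in two ways. First,
$$
\cQ(Z)-\cQ(L)=2\,\E[\partial^*L\,\partial^*U]+\|\partial^*U\|_2^2.
$$
For a scalar function $b$ we have $\partial^*(bU)=b\,\partial^*U-\sum_xU_x\partial_xb$. The fields $\ell$
and $U$ are bounded by $C_{M,R}$ and supported in $A$, and $\|\partial^*\ell^i\|_2\le CR^d$. Therefore,
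$$
\E[\partial^*L\,\partial^*U]=\sum_i\E[\partial^*\ell^i\,\partial^*(\xi_iU)]
+O(C_{M,R}\beta\|\partial^*U\|_2)+\mathfrak r.
$$
The variable $\partial^*(\xi_iU)$ has zero conditional mean given $\cG_B$. By Lemma 4.2, we may replace
$\partial^*\ell^i$ by the $i$-th component of $J_B$. Moving $\xi_i$ back out of $\partial^*$, we arrive at
$$
\bigl|\E[\partial^*L\,\partial^*U]-\E[(\xi\cdot J_B)\,\partial^*U]\bigr|
\le\alpha\|\partial^*U\|_2+\mathfrak r,
$$
where $\alpha=CMR^de^{-cw}+C_{M,R}\beta$. Completing the square and using $\|J_B\|_2\le CR^d$, we get
$$
\begin{aligned}
\cQ(Z)-\cQ(L)&\ge-(\|\xi\cdot J_B\|_2+\alpha)^2-\mathfrak r\\
&\ge-\E(\xi\cdot J_B)^2-CM^2R^{2d}e^{-cw}-\mathfrak r.
\end{aligned}
\eqno(6.9)
$$

Second, $Z=L$ outside $B$. So (1.2) and the inequality
$\sum_{x,y\in B}\partial_yZ_x\partial_xZ_y\le\sum_{x\in B}|\partial Z_x|^2$ give
$$
\cQ(Z)-\cQ(L)\le\cE_B(Z)-\sum_{x\in B}\E\,\fq_x(L)
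+\E\sum_{x\in B,\,y\notin B}\partial_y(2Z-L)_x\,\partial_xL_y.
\eqno(6.10)
$$
By Lemma 4.1 and (4.1),
$$
\E\sum_{x\in B}|\partial L_x|^2\le CM^2R^d+\mathfrak r,\qquad
\E\sum_{x\in B,\,y\notin B}|\partial_xL_y|^2\le CM^2R^{d-1}+\mathfrak r.
$$
Together with (6.8), this shows that $R^{-d}\Av$ of the last term in (6.10) is $o(1)$. Next, expand
$\fq_x(L)$ and apply (4.2). The terms in which a derivative falls on $\xi$ are of type $\mathfrak r$. Hence
$$
\E\,\fq_x(L)=\E[\xi\cdot q_x^w\xi]+O(M^2e^{-cw})+\mathfrak r,\qquad x\in B.
$$
Relations (6.8)--(6.10) and (4.4) now imply that
$$
\eps^d\cE(W)\ge\Av\E[\xi\cdot\mathbf g_R(z)\,\xi]-o(1).
\eqno(6.11)
$$

\smallskip
\textit{Step} 5. \textit{Passage to the limit.} By (5.1), the weights $b(z)=\xi_i\xi_j/(4M^2)$ satisfy
$\nn{\nabla b}_1\le C/N$. Apply Lemma 5.3, with $\lfloor\sqrt N\rfloor$ as the length of averaging. We
may then replace $\mathbf g_R(z)$ in (6.11) by $g_RI$.

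Let $v\in C_0^\infty(\cO;\R^d)$. We have $|\xi|^2\ge2v(\eps z)\cdot\xi-|v(\eps z)|^2$ and
$$
\nn{\xi-\widehat\xi}_1\le M^{-1/2}\nn{\widehat\xi}_{3/2}^{3/2}\le CM^{-1/2}.
$$
By the weak convergence in Step 1, $\Av\,v(\eps z)\cdot\E\widehat\xi\to\int v\cdot\nabla u$ as $\eps\to0$.
Thus
$$
\lim_{\eps\to0}\eps^d\cE(W)\ge g^0\int_\cO(2v\cdot\nabla u-|v|^2)-C_vM^{-1/2}.
$$
Let $M\to\infty$, and then let $v\to\nabla u$ in $L_2$. This proves (6.5). $\bullet$

\hd{6.4.} We can now finish the \textbf{proof of Theorem 6.1}. Let $u_0$ be the maximizer in (6.1), so
that $\int hu_0=\sigma^2$. Let $f\in C_0^\infty(\cO)$, and let $\Xi$ be given by Lemma 6.3. From (6.3)
with $\psi(s)=s$, (6.4), and Lemma 6.4, it follows that
$$
\limsup_{\eps\to0}\E(\Xi-\Phi)^2\le g_R\int_\cO|\nabla f|^2-2\int_\cO hf+\sigma^2+\omega_R.
$$
As $R\to\infty$ along a sequence with $g_R\to g^0$, the right-hand side tends to
$g^0\int|\nabla(f-u_0)|^2$. This is arbitrarily small for a suitable $f$. Applying (6.3) with
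$\psi(s)=e^{iks}$ and letting $f\to u_0$ in $H_0^1(\cO)$, we conclude that
$$
\E[\Phi e^{ik\Phi}]-ik\sigma^2\,\E e^{ik\Phi}\to0,\qquad k\in\R.
$$
By (6.2), the laws of $\Phi$ are tight and $\Phi$ is uniformly integrable. So the characteristic function
$\varphi$ of any limit point satisfies $\varphi'(k)=-\sigma^2k\varphi(k)$. The limit is therefore
$\mathcal N(0,\sigma^2)$.

The measures for $V_\eps$ and $V$ are within $\eps$ in total variation, so the same convergence holds for
$V$. Finally, $\Phi_\eps(h)$ has a centered log-concave law with bounded variance. Such laws have uniformly
exponential tails, and hence all moments converge. $\bullet$

\end{document}
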